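# Special Lagrangian Fibrations and the Monodromy of Ricci-Flat Metrics

Claude

*Autonomous unpublished manuscript*

## §0. Introduction.

Strominger, Yau and Zaslow [18] predicted that a Calabi–Yau manifold near a large complex structure limit is fibred by special Lagrangian tori. Gross [6, Conjecture 3.7] proposed that the monodromy about the limit is then translation by a section of this fibration, just as a Dehn twist translates the circles of an elliptic curve. From this he derived the limiting Yukawa couplings and, for threefolds, the equality of the weight and Leray filtrations.

The fibrations are now known to exist on almost all of the manifold, by work of Li [11], [12] and Blum and Liu [1]. Those results describe the Ricci-flat metric on one member $X_t$ at a time. They do not control its derivative in $t$, which is what governs parallel transport. Monodromy has been described by translations in other settings: topologically by Clemens [4], on the cohomology of toric degenerations by Gross and Siebert [8], and for specially constructed Kähler forms by Fernández de Bobadilla and Pełka [5]. These descriptions do not involve the Ricci-flat metrics.

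The Ricci-flat Kähler forms single out a representative of the monodromy, their symplectic parallel transport $\Phi_t:X_t\to X_t$. We show that this map is itself a translation along the special Lagrangian fibres, up to an error which is a power of $|t|$. For every polarized maximal degeneration with semistable reduction, in every dimension, we prove the following.

* On a region carrying as much of the volume as we please, in action-angle coordinates of the special Lagrangian fibration,
$$\Phi_t(b,\vartheta)=(b,\ \vartheta+\nabla H_t(b))+O(|t|^\kappa),\qquad \kappa>0,$$
with all derivatives. The Lagrangian section $\nabla H_t$ converges to the tautological section of the integral affine structure. A Hamiltonian isotopy of size $O(|t|^\kappa)$ removes the error (Theorem 4.1).
* Without any isotopy, a fraction of the volume tending to $1$ is filled by invariant Lagrangian tori on which $\Phi_t$ is exactly conjugate to a translation (Theorem 4.2).
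* In $L^2$ on the whole of $X_t$, the harmonic Kodaira–Spencer form is asymptotic to the infinitesimal translation. On the part of the cohomology generated by the holomorphic volume form, the weight of a harmonic form is asymptotically twice its degree along the tori (Theorem 5.1).

This establishes Gross's conjecture on the generic region, for the canonical representative of the monodromy. It falls short of the full statement in two ways. We say nothing pointwise near singular fibres. We also treat one loop at a time, so we do not show that the sections belonging to different boundary divisors form a basis.

In §1 we fix the setting and state the results we quote. §2 contains three identities for the horizontal vector field. The main estimate is in §3. Ellipticity along $X_t$ controls this field only up to an arbitrary local holomorphic vector field, and we remove that ambiguity by an energy inequality in the direction of the parameter. §4 integrates the field, and §5 treats harmonic forms.

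*A note on notation:* $T^n=\mathbf R^n/\mathbf Z^n$. Repeated indices are summed, and subscripts on $\varphi,u,c,\ell$ denote derivatives. Constants $C$ are independent of $t$. A special Lagrangian may have any constant phase.

## §1. Maximal Degenerations and Their Monodromy.

Let $\mathcal X\to\Delta^*$ be a smooth projective family of connected $n$-folds, with a relatively ample line bundle $L$ and a nowhere vanishing relative holomorphic $n$-form $\Omega$. We assume that the family has a projective semistable model over $\Delta$, to which $L$ extends and on which $\Omega$ is meromorphic. For any algebraic family this holds after a finite base change, which replaces the monodromy by a power. We also assume that the degeneration is *maximal*: the logarithm $N$ of the monodromy on $H^n$ satisfies $N^n\ne0$.

Multiply $\Omega$ by a power of $t$ so that it is a relative logarithmic form which does not vanish on the whole central fibre. The essential skeleton $B$ has dimension $n$. Its $n$-simplices correspond to the points where $n+1$ components of the central fibre meet and $\Omega$ does not vanish. Near such a point $t=z_0\cdots z_n$. Put
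$$t=e^{2\pi i s},\quad s=r+iy,\qquad z_j=e^{2\pi i w_j},\quad w_j=\theta_j+iyx_j\quad(1\le j\le n).$$
Then $x$ is an integral affine coordinate on the open simplex, and
$$\Omega=h\,dw_1\wedge\cdots\wedge dw_n,$$
with $h$ holomorphic in $z_0,\ldots,z_n$ and $h(0)\ne0$. For $U$ relatively compact in the open simplex and $t$ small, write
$$X_t(U)=\{x\in U\}\cong U\times T^n.$$

Let $\omega_t\in c_1(L|_{X_t})$ be the Ricci-flat Kähler form, which depends smoothly on $t$. Choose a Hermitian metric on $L$ whose Chern form $\omega$ restricts to $\omega_t$ on each $X_t$. It is unique up to multiplication by a function of $t$. In a trivialization of $L$ on the model near one of the above points, write $\omega=i\partial\bar\partial\varphi$.

**Definition 1.1.** The $\omega$-orthogonal complements of the fibres form a connection on $\mathcal X\to\Delta^*$, independent of the choice just made. The *Ricci-flat monodromy* $\Phi_t$ is its parallel transport from $s$ to $s+1$. It is a symplectomorphism of $(X_t,\omega_t)$.

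We use the metric SYZ theorem in the following form.

**Theorem 1.2.** ([11], [12], [1]) *There is an open subset $B^\circ$ of full measure in the union of the open $n$-simplices of $B$, and a smooth function $u$ on $B^\circ$ whose Hessian is positive definite with locally constant determinant, with the following property. For every ball $U\Subset B^\circ$ there are constants $a_t$ such that*
$$y^{-1}\varphi-a_t-u(x)\longrightarrow0\qquad(t\to0)$$
*uniformly on $X_t(U)$, together with all derivatives in the coordinates $W=w/y$.*

In [11] this convergence is derived from a comparison property of the non-archimedean Calabi–Yau potential. In [12] the form of that property which is needed is derived from the existence of valuatively independent bases, and such bases are constructed in [1]. Nothing else from these papers is used below.

We need three further facts. First, the fraction of the volume of $X_t$ lying in $X_t(U)$ tends to $\mu(U)$, where $\mu$ is a probability measure on $B$ which is a positive multiple of Lebesgue measure on each $n$-simplex [2]. Second, by [13],
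$$\operatorname{diam}(X_t,\omega_t)^2\le Cy.\tag{1.1}$$
Third, by the nilpotent orbit theorem [15], $\|\Omega\|^2=|\int_{X_t}\Omega\wedge\bar\Omega|$ is a polynomial of degree $n$ in $y$, up to an error which decays exponentially along with its derivatives. Hence
$$\Theta:=-\partial_s\partial_{\bar s}\log\|\Omega\|^2=\frac{n}{4y^2}+O(y^{-3}).\tag{1.2}$$

*Example 1.3.* For the elliptic curves $\mathbf C/(\mathbf Z+s\mathbf Z)$ one can take $\varphi=(\operatorname{Im}w)^2/y$. The horizontal lift of $\partial_s$ is $\partial_s+x\,\partial_w$, so $\Phi_t(x,\theta)=(x,\theta+x)$ is the linear Dehn twist.

## §2. The Horizontal Lift.

Work in the holomorphic coordinates $(w,s)$, and put $g_{j\bar k}=\varphi_{j\bar k}$. The horizontal lift $v=\partial_s+v^j\partial_j$ of $\partial_s$ is characterized by
$$v(\varphi_{\bar k})=\varphi_{s\bar k}+v^jg_{j\bar k}=0.\tag{2.1}$$
Set
$$A^j_{\bar k}=\partial_{\bar k}v^j,\qquad c=-i\,\omega(v,\bar v)=v(\varphi_{\bar s}).$$
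Both $A$ and $c$ are defined on all of $X_t$, and $A$ represents the Kodaira–Spencer class. Identities of the following kind are due to Schumacher [16]; see [3] for the Calabi–Yau case. We include the computation.

**Lemma 2.1.** *We have*
$$g^{l\bar k}\partial_l\big(g_{j\bar m}\,\partial_{\bar k}v^j\big)=0,\tag{2.2}$$
$$\partial_{\bar s}v^j+A^j_{\bar m}\overline{v^m}=-g^{j\bar k}c_{\bar k},\tag{2.3}$$
$$g^{j\bar k}c_{j\bar k}=\Theta-|A|^2.\tag{2.4}$$
*In particular $A$ is harmonic, and the mean value of $|A|^2$ on $X_t$ is $\Theta$.*

Proof. Put $\ell=\log\det(g_{j\bar k})$. Ricci-flatness says that
$$\ell=\log|h|^2-\log\|\Omega\|^2+\text{const}.$$
Thus $\partial\bar\partial\ell=\Theta\,ds\wedge d\bar s$ on the total space.

Applying $\partial_{\bar m}$ to (2.1) shows that $g_{j\bar k}A^j_{\bar m}$ is symmetric in $k$ and $m$. Applying $g^{l\bar k}\partial_l$ to (2.1) gives
$$\partial_jv^j+v(\ell)=0.\tag{2.5}$$
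By the symmetry, the left side of (2.2) equals $\partial_jA^j_{\bar m}+\ell_jA^j_{\bar m}$. Since $v(\ell_{\bar m})=0$, this is $\partial_{\bar m}$ of the left side of (2.5). This proves (2.2).

Next, applying $\partial_{\bar s}$ to (2.1) gives $v(\varphi_{\bar k\bar s})=-g_{j\bar k}\partial_{\bar s}v^j$. Conjugating (2.1) gives $\varphi_{j\bar s}=-g_{j\bar m}\overline{v^m}$. Substitute both into
$$c_{\bar k}=v(\varphi_{\bar s\bar k})+A^j_{\bar k}\varphi_{j\bar s}$$
and use the symmetry again to obtain (2.3).

Finally, put $\xi^j=g^{j\bar k}c_{\bar k}$, so that (2.3) reads $\bar v(v^j)=-\xi^j$. Applying $\bar v$ to (2.5) yields
$$0=-\partial_j\xi^j-A^j_{\bar m}\overline{A^m_{\bar j}}-\xi^j\ell_j+\Theta.$$
Here $\partial_j\xi^j+\xi^j\ell_j=g^{j\bar k}c_{j\bar k}$, and $A^j_{\bar m}\overline{A^m_{\bar j}}=|A|^2$ by the symmetry. This is (2.4). Integrating it over $X_t$ gives the last assertion. •

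## §3. The Horizontal Lift Near the Limit.

Fix a ball $U\Subset B^\circ$. Our arguments start on a slightly larger concentric ball and shrink it finitely many times. We do not record this in the notation.

Call a family of functions on $X_t(U)$ *bounded* if each of its derivatives in $W=w/y$, including the zeroth, is bounded uniformly in $t$. Call it *negligible* if, for some $\kappa>0$, each such derivative is $O(|t|^\kappa)$.

Since $|t|=e^{-2\pi y}$, multiplication by a power of $y$ preserves negligibility. So negligibility can equally be tested in the coordinates $(x,\theta)$. By interpolation, a bounded family whose $L^2(dx\,d\theta)$ norm is $O(|t|^\kappa)$ is negligible. The functions $z_0,\ldots,z_n$ are negligible, and therefore so is $h-h(0)$.

We lift functions to the tube $\{\operatorname{Im}W\in U\}$, where they have periods $y^{-1}\mathbf Z^n$ in $\operatorname{Re}W$. By Theorem 1.2,
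$$G_{j\bar k}:=y\,g_{j\bar k}\to\tfrac14u_{jk}(x),\qquad \varphi_{\bar k}\to\tfrac i2u_k(x),\tag{3.1}$$
with all $W$-derivatives. Interior elliptic estimates on the tube are therefore uniform in $t$.

**Proposition 3.1.** *The functions $v^j$ are bounded, and $v^j-x_j\to0$ uniformly with all $W$-derivatives.*

Proof. *Step 1: estimates along $X_t$.* The set $X_t(U)$ carries a definite fraction of the volume. By periodicity, the mean of a non-negative function over a ball of fixed radius in the tube is at most $C$ times its mean over $X_t$.

By Lemma 2.1 and (1.2), $yA$ is therefore bounded in $L^2$ on such balls. It is harmonic, so it is bounded.

On a closed Ricci-flat manifold of diameter $D$, the heat kernel at time $D^2$ is at least $C^{-1}/\mathrm{Vol}$ [10]. In time $D^2$ the heat flow thus contracts the $L^1$ norm of functions of mean zero by a definite factor. Integrating in time gives
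$$\|f-\operatorname{mean}f\|_{L^1}\le CD^2\|\Delta f\|_{L^1}.$$
With (1.1), (1.2) and (2.4), this shows that $\tilde c=y(c-\operatorname{mean}c)$ has bounded mean absolute value on $X_t$. On the tube, (2.4) becomes
$$G^{j\bar k}\,\partial_{W_j}\partial_{\bar W_k}\tilde c=y^2\Theta-|yA|^2.$$
Hence $\tilde c$ is bounded, and $g^{j\bar k}c_{\bar k}=O(1/y)$. Now (2.3) gives, for the vector $\mathbf v=(v^1,\ldots,v^n)$,
$$|\partial_{\bar s}\mathbf v|\le\frac Cy\,(1+|\mathbf v|).\tag{3.2}$$

*Step 2: an estimate in the parameter.* Take a point $(w_0,s_0)$ with $x_0\in U$ and $y_0$ large. Keep $w=w_0$ fixed and let
$$s=s_0+\varepsilon y_0\zeta,\qquad|\zeta|<1.$$
Here $\varepsilon>0$ is fixed and so small that $x=x_0/(1+\varepsilon\operatorname{Im}\zeta)$ stays in the slightly larger ball. Regard $\mathbf v$ and $I_k=\varphi_{\bar k}$ as functions of $\zeta$. By (2.1), (3.1) and (3.2),
$$\partial_\zeta I_k=-\frac{\varepsilon}{1+\varepsilon\operatorname{Im}\zeta}\,G_{j\bar k}v^j,\qquad|I_k|\le C,\qquad|\partial_{\bar\zeta}\mathbf v|\le C(1+|\mathbf v|).\tag{3.3}$$

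Let $\chi$ be a cutoff function on the unit disc. Multiply the first equation by $\chi^2\overline{v^k}$, sum over $k$, and integrate by parts. The derivative which falls on $\overline{v^k}$ is $\overline{\partial_{\bar\zeta}v^k}$, which is the one controlled by (3.3). As $G$ is uniformly positive,
$$\int\chi^2|\mathbf v|^2\le C\left|\int I_k\,\partial_\zeta\big(\chi^2\overline{v^k}\big)\right|\le C+C\int\chi|\mathbf v|.$$
So $\mathbf v$ is bounded in $L^2$ on a smaller disc.

The last inequality of (3.3) and the interior estimates for $\partial_{\bar\zeta}$ now bound $\mathbf v$ successively in $W^{1,2}$, $L^4$, $W^{1,4}$ and $C^{1/2}$ near $\zeta=0$. In particular $|\mathbf v|\le C$ on $X_t(U)$. The elliptic system (2.2) then bounds all its $W$-derivatives.

*Step 3: the limit.* Take any sequence of points $(w_0,s_0)$ with $y_0\to\infty$ and $x_0$ convergent. By Step 2, a subsequence of the functions $\mathbf v(\zeta)$ converges uniformly near $0$, say to $\mathbf v_\infty$. By (3.1), $I_k$ converges uniformly to $\frac i2u_k(x)$, and
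$$\partial_\zeta\big(\tfrac i2u_k(x)\big)=-\frac{\varepsilon}{1+\varepsilon\operatorname{Im}\zeta}\cdot\tfrac14u_{jk}(x)\,x_j.$$
Pass to the limit, as distributions, in the first equation of (3.3). This gives $u_{jk}v^j_\infty=u_{jk}x_j$, so $\mathbf v_\infty=x$. Hence $\mathbf v-x\to0$ uniformly, and the derivatives converge by interpolation. •

We next show that the dependence on the angles is far smaller than this convergence suggests. For K3 surfaces, exponential closeness of the metric to a semi-flat one goes back to Gross and Wilson [9].

**Proposition 3.2.** *The functions $\varphi$ and $v^j$ differ negligibly from their averages over the tori $\{x=\mathrm{const}\}$.*

Proof. We first prove a general statement. Suppose that $f$ is a bounded vector-valued function with mean zero on every torus, and that
$$G^{j\bar k}\partial_{W_j}\partial_{\bar W_k}f+Q(\nabla f)=e,$$
where $\nabla$ is the gradient in $W$, $Q$ is linear with bounded coefficients, and $e$ is negligible. We claim that $f$ is negligible.

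Let $E(\rho)$ be the integral of $|f|^2\,dx\,d\theta$ over the part of the tube lying above the ball of radius $\rho$ concentric with $U$. The tori have side $1/y$ in the coordinates $W$. The Poincaré inequality on them bounds $E(\rho)$ by $Cy^{-2}$ times the corresponding integral of $|\nabla f|^2$.

Test the equation against $\chi(x)^2\bar f$, where $\chi$ falls from $1$ to $0$ between the radii $\rho$ and $\rho+R/y$. Combining the result with the Poincaré inequality gives
$$E(\rho)\le C\,(R^{-2}+y^{-2})\,E(\rho+R/y)+O(|t|^{2\kappa}).$$
Fix $R$ so large that the coefficient is at most $\frac12$ for large $y$. Between two fixed radii this inequality can be iterated at least $y/C$ times. So $E$ is exponentially small in $y$ at the smaller radius, and the claim follows.

Apply the claim to $f=\partial(\varphi/y)/\partial\operatorname{Re}W_l$. Its equation is obtained by differentiating
$$\log\det G=\log|h|^2+\text{const},$$
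and the right side is negligible because $h-h(0)$ is. This proves the assertion for $\varphi$.

In particular, the angular derivatives of the coefficients of (2.2) are negligible. Differentiating (2.2), we may then apply the claim to $f=\partial\mathbf v/\partial\operatorname{Re}W_l$. •

## §4. The Monodromy Action on the Fibration.

Let $P=\frac12\nabla u(U)$, and let $H$ be the Legendre transform of $u/2$, so that
$$\nabla H\big(\tfrac12\nabla u(x)\big)=x.$$
As before, the objects below are defined over a slightly larger domain than the one named.

**Theorem 4.1.** *For every ball $U\Subset B^\circ$ there is a $\kappa>0$ such that the following hold for all small $t$.*

*(1) There is an open set $Y_t\subseteq X_t$ with coordinates $(b,\vartheta):Y_t\cong P\times T^n$ in which $\omega_t=d\vartheta_j\wedge db_j$ and the fibres of $b$ are special Lagrangian. As functions of $(x,\theta)$, these coordinates converge in $C^\infty$ to $(\frac12\nabla u(x),\theta)$.*

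*(2) There are functions $H_t\to H$ in $C^\infty(P)$ such that, for every $k$, the map $\Phi_t$ is within $O(|t|^\kappa)$ in $C^k(P\times T^n)$ of the translation*
$$T_t(b,\vartheta)=(b,\ \vartheta+\nabla H_t(b)).$$

*(3) There is a Hamiltonian diffeomorphism $\Psi_t$ of $X_t$ such that $\Phi_t\circ\Psi_t=T_t$ on $Y_t$. It is supported near $Y_t$ and is within $O(|t|^\kappa)$ of the identity in every $C^k$.*

For any $\delta>0$, finitely many balls with disjoint closures in $B^\circ$ have total $\mu$-measure greater than $1-\delta$. The theorem therefore applies simultaneously on a fraction $1-\delta$ of the volume of $X_t$.

Proof. (1) The existence of the fibration is the perturbation argument of Zhang [19], as used in [11]. We repeat it in order to keep track of the errors.

The form $\lambda=\operatorname{Im}\partial\varphi$ is a single-valued primitive of $\omega$ on our chart in $\mathcal X$. Let $\varphi^0(x)$ be the torus average of $\varphi/y$, and put $p=\frac12\nabla\varphi^0(x)$. Then $p\to\frac12\nabla u$ in $C^\infty$, so $p$ is a coordinate on the base. Write $x(p)$ for the inverse map. By Proposition 3.2,
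$$\lambda|_{X_t}=-p_j\,d\theta_j+\text{negligible}.\tag{4.1}$$
Moser's argument gives coordinates $(p',\theta')$, differing negligibly from $(p,\theta)$, in which $\omega_t=d\theta'_j\wedge dp'_j$.

For $b\in P$ and a function $F$ on $T^n$ of mean zero, the torus
$$p'=b+y^{-1}\nabla F(\theta')$$
is Lagrangian. For $F$ in a fixed small ball of $C^{k+2,\alpha}$, the restriction of $\Omega$ to this torus is
$$h(0)\big(\det(1+iM\operatorname{Hess}F)+\text{negligible}\big)\,d\theta'_1\wedge\cdots\wedge d\theta'_n.$$
Here $M$ is the positive definite matrix $\partial x/\partial p$, evaluated at $b+y^{-1}\nabla F$.

We want the argument of this expression to be constant. At $F=0$ it is constant up to a negligible error. Its linearization there differs negligibly from
$$F\mapsto\operatorname{tr}(M(b)\operatorname{Hess}F),$$
which is invertible modulo constants, uniformly in $b$ and $t$. The implicit function theorem gives a unique small solution $F(b,\theta')$, which is smooth and negligible. The equations
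$$p'=b+y^{-1}\partial_{\theta'}F,\qquad\vartheta=\theta'+y^{-1}\partial_bF$$
define symplectic coordinates $(b,\vartheta)$ which differ negligibly from $(p,\theta)$. This proves (1).

(2) The map $\Phi_t$ is the time one flow of $V=v+\bar v$ on the hypersurface $\{y=\text{const}\}$. In the coordinates $(r,x,\theta)$,
$$V=\partial_r+\operatorname{Re}v^j\,\partial_{\theta_j}+y^{-1}\operatorname{Im}v^j\,\partial_{x_j}.$$
The estimates of §3 are uniform in $r$, so the trajectories stay in our chart.

Replace each $v^j$ by its torus average. By Proposition 3.2 and Gronwall's inequality, this changes the time one map negligibly. The new flow commutes with translations in $\theta$, so
$$\Phi_t(x,\theta)=\big(q_t(x),\ \theta+\rho_t(x)\big)+\text{negligible}.$$
By Proposition 3.1, both $q_t(x)$ and $\rho_t(x)$ converge to $x$ in $C^\infty$.

The field $V$ lies in the kernel of the restriction of $\omega$ to the hypersurface. Hence $\omega$ vanishes on the cylinder swept out by any loop $\gamma\subset X_t(U)$, and
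$$\int_{\Phi_t(\gamma)}\lambda=\int_\gamma\lambda.\tag{4.2}$$
Apply this to the coordinate circles and use (4.1). It shows that $p(q_t(x))-p(x)$ is negligible, and hence so is $q_t(x)-x$. Regarding $\rho_t$ as a function of $b$, we have
$$\Phi_t(b,\vartheta)=(b,\ \vartheta+\rho_t(b))+\text{negligible}.$$

Since $\Phi_t$ is symplectic, $d(\rho_t\cdot db)$ is negligible. By the Poincaré lemma, $\rho_t$ differs negligibly from a gradient $\nabla H_t$. This gradient converges to $\nabla H$, so $H_t\to H$ for a suitable choice of constants.

(3) The form $\lambda+b_j\,d\vartheta_j$ is closed, and $\Phi_t$ preserves the homology classes of loops in the chart. So (4.2) says that $\Phi_t$ is *exact*, meaning that it changes $b_j\,d\vartheta_j$ by an exact form. The translation $T_t$ is also exact.

Thus $\Phi_t^{-1}\circ T_t$ is exact and negligibly close to the identity. It is given by a single-valued negligible generating function $S$. Let $\chi(b)$ be a cutoff equal to $1$ near $\overline P$. The generating functions $\tau\chi S$, for $0\le\tau\le1$, define a compactly supported Hamiltonian isotopy. Take $\Psi_t$ to be its endpoint. •

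Since $H$ is strictly convex, the translation satisfies the twist condition. This gives an exact statement about $\Phi_t$ itself.

**Theorem 4.2.** *For every $\delta>0$ there is a $\kappa>0$ such that, for all small $t$, a fraction at least $1-\delta$ of the volume of $X_t$ is covered by $\Phi_t$-invariant Lagrangian tori with the following properties. On each of them $\Phi_t$ is conjugate to a Diophantine translation. Each lies within $O(|t|^\kappa)$, in $C^1$, of a special Lagrangian fibre.*

Proof. We use the KAM theorem in the following form; see [14] for flows and [17] for maps. Suppose $H$ is real analytic near $\overline P$ and $\nabla H$ is a diffeomorphism there. Fix $\tau>n$, an integer $m$, and $\delta'>0$. Then there is a $\nu>0$ such that every smooth exact symplectic map $\Phi$ sufficiently $C^\infty$-close to $(b,\vartheta+\nabla H(b))$ has invariant Lagrangian tori covering all but a fraction $\delta'$ of $P\times T^n$. They have parametrizations $K$, uniformly $C^m$-close to maps $\vartheta\mapsto(\text{const},\vartheta)$, with
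$$\Phi(K(\vartheta))=K(\vartheta+\alpha),\qquad\operatorname{dist}(l\cdot\alpha,\mathbf Z)\ge\nu|l|^{-\tau}\quad(0\ne l\in\mathbf Z^n).$$

Our function $u$ is a smooth strictly convex solution of $\det\operatorname{Hess}u=\text{const}$, so $u$ and $H$ are real analytic. The map $\Phi_t$ is exact and converges to the model by Theorem 4.1. The KAM theorem therefore applies over each of finitely many disjoint balls of total measure close to $1$. This gives the tori and the volume bound.

By Theorem 4.1(2),
$$b(K(\vartheta+\alpha))-b(K(\vartheta))=O(|t|^\kappa)\quad\text{in }C^m.$$
Take $m>n+\tau+1$ and divide the Fourier coefficients by $e^{2\pi il\cdot\alpha}-1$. It follows that $b\circ K$ is within $O(|t|^\kappa)$ of a constant in $C^1$. •

*Remark 4.3.* The limiting translation is by the section $\theta=x\bmod\mathbf Z^n$, which does not depend on the choice of integral affine coordinates. Its class is the radiance obstruction, which corresponds to the polarization of the mirror in [8]. Its $k$-th multiple meets the zero section exactly over the points of $\frac1k\mathbf Z^n$, always with the same sign. This agrees with the leading term of the mirror Riemann–Roch formula [6, Conjecture 4.9]. The lower terms depend on the singular fibres and are not addressed here.

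## §5. Harmonic Forms and the Weight Filtration.

So far the complement of the fibred region has been ignored. It has small volume, but harmonic forms could still concentrate there. We show that those governing the monodromy do not.

In this section $U$ is a finite union of disjoint balls, relatively compact in $B^\circ$. Define forms $\Omega_{(k)}$ on $X_t(U)$ by
$$h(0)\bigwedge_{j=1}^n(d\theta_j+\zeta\,y\,dx_j)=\sum_{k=0}^n\zeta^{\,n-k}\,\Omega_{(k)},$$
and extend them by zero. The form $\Omega_{(k)}$ has degree $k$ along the tori, so it belongs to the $k$-th step of the Leray filtration. These are the semi-flat forms studied in [7].

Let $W_\bullet$ be the monodromy weight filtration on $H^n(X_t,\mathbf C)$. We identify cohomology classes with harmonic forms, and scale the $L^2$ norm so that it agrees with our earlier $\|\Omega\|$.

**Theorem 5.1.** *(1) On $X_t(U)$ we have $2yA^j_{\bar k}\to i\delta_{jk}$, and*
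$$\frac{\int_{X_t\setminus X_t(U)}|A|^2}{\int_{X_t}|A|^2}\longrightarrow1-\mu(U).$$

*(2) There are harmonic $n$-forms $\eta_0,\ldots,\eta_n$ on $X_t$ with the following property. For every $\delta>0$ there is a $U$ such that*
$$\limsup_{t\to0}\frac{\|\eta_k-\Omega_{(k)}\|}{\|\Omega\|}\le\delta\qquad(0\le k\le n).$$
*The class of $\eta_0$ spans $W_0$. The angle between $\eta_k$ and $W_{2k}$ tends to $0$, while for $k\ge1$ its angle with $W_{2k-1}$ stays bounded below.*

Proof. (1) The first assertion is the derivative of Proposition 3.1. It gives $|2yA|^2\to n$ on $X_t(U)$. By Lemma 2.1 and (1.2), the mean of $|2yA|^2$ over all of $X_t$ also tends to $n$. The second assertion follows.

(2) We use Schmid's $SL_2$-orbit theorem [15] for the primitive cohomology, which contains $W_0$ and $\Omega$. It gives real automorphisms $e(s)$, preserving the polarization and $W_\bullet$, which carry the Hodge structures of $X_t$ to a convergent family. The limit, with its weight filtration, is a sum of tensor products of pure Hodge structures with the spaces $\operatorname{Sym}^mH^1(E)$. Here $E=\mathbf C/(\mathbf Z+i\mathbf Z)$, with $dx$ of weight $0$ and $d\theta$ of weight $2$.

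Since $N^n\ne0$ and $h^{n,0}=1$, the summand $\operatorname{Sym}^nH^1(E)$ occurs exactly once, and it contains both $W_0$ and the $(n,0)$ line. Computing in this summand, a generator $\eta$ of $W_0$ satisfies
$$\frac{|\langle\eta,\Omega\rangle|^2}{\|\eta\|^2\,\|\Omega\|^2}\longrightarrow2^{-n}.\tag{5.1}$$
Let $\eta_0\in W_0$ be determined by $\langle\eta_0,\Omega\rangle=(-i/2)^n\|\Omega\|^2$.

Choose a cutoff $0\le\chi(x)\le1$ supported in $U$. The form $\beta=\chi\,\Omega_{(0)}$ is smooth and closed on $X_t$. Its class is a combination of the Poincaré duals of the tori, so it lies in $W_0$ [6, Observation 3.3].

The pointwise norm of $\Omega$ is constant, and $\Omega$ differs negligibly from $\sum i^{n-k}\Omega_{(k)}$ on $X_t(U)$. By (3.1),
$$\frac{\|\beta\|^2}{\|\Omega\|^2}\to2^{-n}\!\int\chi^2d\mu,\qquad\frac{\langle\beta,\Omega\rangle}{\|\Omega\|^2}\to\Big(\frac{-i}2\Big)^n\!\int\chi\,d\mu.$$
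Since $\Omega$ is harmonic, the harmonic part of $\beta$ is $m_t\eta_0$ with $m_t\to\int\chi\,d\mu$. By (5.1) and Pythagoras,
$$\frac{\|\beta-m_t\eta_0\|^2}{\|\Omega\|^2}\longrightarrow2^{-n}\left(\int\chi^2d\mu-\Big(\int\chi\,d\mu\Big)^2\right).$$
Choosing $U$ and $\chi$ with $\int\chi\,d\mu$ close to $1$ proves the estimate for $k=0$.

Now substitute $d\theta=(dw+d\bar w)/2$ and $y\,dx=(dw-d\bar w)/2i$. This gives universal constants $a_{kl}$ with
$$\Omega_{(k)}=\sum_la_{kl}\,\big(\Omega_{(0)}\big)^{n-l,l}.$$
Define $\eta_k=\sum_la_{kl}\,\eta_0^{\,n-l,l}$. The decomposition into types is pointwise orthogonal and preserves harmonic forms. So the estimate for $k=0$ implies the estimate for every $k$.

Finally, $e(s)$ preserves the line $W_0$, and after applying $e(s)$ the Hodge projections and the Hodge metric converge. Up to a phase, $e(s)\eta_k/\|\Omega\|$ therefore converges to a non-zero multiple of
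$$(d\theta)^k(dx)^{n-k}\in\operatorname{Sym}^nH^1(E).$$
This vector lies in $W_{2k}$ and not in $W_{2k-1}$, which proves the assertion about angles. •

**Corollary 5.2.** *Suppose that $X_t$ is a simply connected Calabi–Yau threefold with $h^{2,1}=1$. Then, in the sense of Theorem 5.1(2), the harmonic representatives of $W_{2k}$ are asymptotic in $L^2(X_t)$ to the span of $\Omega_{(0)},\ldots,\Omega_{(k)}$.*

Proof. Here $b_3=4$ and $\dim W_{2k}=k+1$. The forms $\eta_0,\ldots,\eta_3$ are asymptotically orthogonal, with norms comparable to $\|\Omega\|$. Hence the span of $\eta_0,\ldots,\eta_k$ approaches $W_{2k}$. •

This is the equality of the weight and Leray filtrations predicted in [6, Conjecture 3.2(3)], in asymptotic form on harmonic representatives, with no hypothesis on the singular fibres.
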